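\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathrsfs,esint}
\usepackage[totalwidth=15cm,totalheight=22cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\renewcommand{\H}{\mathscr H}
\newcommand{\ep}{\varepsilon}
\newcommand{\hes}{\operatorname{Hess}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Sobolev charts under a lower curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that lower bounds on the sectional curvature and on the volume of unit balls control one derivative of the Riemannian metric. Given $q<2$, every point has a uniformly biLipschitz chart of definite size in which the metric is bounded in $W^{1,q}$. Hence a noncollapsed limit of such manifolds is a $W^{1,q}$ Riemannian manifold, singular points included, and the metrics converge weakly in $W^{1,q}$. On the manifold part of an arbitrary Alexandrov space we obtain the same regularity, in place of Perelman's $BV$ regularity. The results fail for $q=2$.
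\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper is concerned with the regularity of the Riemannian metric under a lower bound on the sectional curvature. Let $X$ be an $N$-dimensional Al\-ex\-an\-drov space and $X^*$ its set of quasiregular points. Otsu and Shioya \cite{OS} found a Riemannian metric on $X^*$ that induces the distance, and Perelman \cite{DC} constructed charts of $X^*$ in which its components have bounded variation. The $DC$ calculus of Ambrosio and Bertrand \cite{AB} is built on this regularity, and its Christoffel symbols are measures. For surfaces, the same authors \cite{ABS} proved that the components belong to $W^{1,q}$, $q<2$, away from a discrete set. Their argument relies on Reshetnyak's isothermal coordinates and is confined to dimension two. Moreover, the $DC$ charts do not reach the points outside $X^*$. For the same reason, on smooth manifolds their size is not controlled by curvature and volume.

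Our main result (Theorem~\ref{main}) gives the optimal Sobolev exponent in every dimension, on charts of definite size.

\medskip
\noindent\emph{Let $q<2$ and $v>0$. Let $X$ be a complete $N$-dimensional Riemannian manifold with sectional curvature at least $-1$, or a noncollapsed limit of such manifolds, and suppose that $B(x,1)$ has volume at least $v$. Then $x$ is the centre of a chart of radius $r$ in which
$$L^{-2}\delta_{ab}\le g_{ab}\le L^2\delta_{ab},\qquad \|g_{ab}\|_{W^{1,q}}\le L,$$
where $r$ and $L$ depend only on $N,q,v$.}
\medskip

In particular, noncollapsing sequences subconverge weakly in $W^{1,q}$ (Theorem~\ref{conv}). For an arbitrary Alexandrov space we obtain Sobolev charts on $X^*$ (Theorem~\ref{star}), so that the Christoffel symbols are $L^q$ functions. Flat cones show that $q=2$ cannot be reached. We make no claim at the points outside $X^*$ of a space that is not a limit of manifolds. Our charts are not claimed to be $DC$, and the question of $DC$ stability raised in \cite{Kstab} is not addressed.

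The theorem is a version of Cheeger--Gromov compactness with a one-sided curvature bound. The $W^{1,q}$ estimates of Anderson and Cheeger \cite{AC} require a lower bound on the injectivity radius; see \cite{HZ} for recent synthetic results under such a bound. Without it, harmonic coordinates near regular points have square integrable Hessian \cite{BNS}, but they degenerate at cone points. BiLipschitz charts, with no control on the derivatives of the metric, are constructed for surfaces in \cite{BL} and at regular points of noncollapsed $RCD$ spaces in \cite{OA}. Perelman announced a biLipschitz form of his stability theorem, see \cite{Kstab}. Its case of sequences of manifolds is obtained below along the way.

The proof uses a class of biLipschitz maps that we call \emph{tame}. Roughly speaking, they are almost affine at small scales, away from a set of codimension almost two. This is a first order condition, stable under compositions and limits, and yet a tame chart is close in Lipschitz norm to a Sobolev chart. We construct tame charts by induction on a density, following cone points through the scales as in the neck decompositions of \cite{CJN,LN}. Local charts are glued with Sullivan's hyperbolic version \cite{Su} of the Edwards--Kirby method \cite{EK}; see \cite{SS,Al} for Lipschitz deformation theory on singular spaces. For handles of index zero, Sullivan's construction is singular along a hypersurface, which destroys Sobolev regularity. We avoid these handles by first making all local charts agree on a family of small balls.

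The first part introduces tame maps. The next one constructs tame charts at quasiregular points and turns tame charts into Sobolev charts. We then study the extension of tame embeddings, and use it to build uniform tame charts on manifolds. The main theorems are deduced in the last part. The appendix contains the handle lemma.

\section{Tame maps}

\subsection{Conventions}
A \emph{space} is a complete Alexandrov space without boundary, of dimension $N\ge2$ and curvature at least $-1$. A \emph{manifold} is a space that is a smooth Riemannian manifold. We write $|E|=\H^N(E)$. Convergence means pointed Gromov--Hausdorff convergence to a limit of the same dimension. Volumes then converge \cite{BGP}, and the limit has no boundary \cite{Kstab}. A space is \emph{smoothable} if it is a limit of manifolds. A \emph{$\delta$-approximation} $(X,x)\to(X',x')$ is a pointed map on $B(x,1/\delta)$ with distortion at most $\delta$, whose image is $\delta$-dense in $B(x',1/\delta-\delta)$. Maps from $X$ to $X_i$ \emph{converge to the identity} if their distance from the approximations realizing $X_i\to X$ tends to zero.

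Spaces satisfy the $RCD(-(N-1),N)$ condition \cite{Pe2,ZZ}. We use the Poincar\'e inequality, the Gaussian bounds for the heat kernel and its derivatives \cite{JLZ}, cut-off functions with bounded Laplacian \cite{MN}, and the inequalities \cite{Gi}
\begin{equation}\label{boch}
\|\hes u\|_2^2\le\|\Delta u\|_2^2+(N-1)\|\nabla u\|_2^2,\qquad
|\nabla\langle\nabla u,\nabla u'\rangle|\le|\hes u||\nabla u'|+|\hes u'||\nabla u|.
\end{equation}

We fix $p\in(1,2)$. Unless otherwise stated, constants may depend on $N$, $p$ and a lower bound for the volume of unit balls.

An \emph{embedding} is an open, injective, locally biLipschitz map defined on an open set. It is an \emph{$L$-embedding} if its local biLipschitz constants are at most $L$. As spaces are geodesic, it suffices to bound the pointwise constants. If $\phi$ is an embedding defined near $\bar B(x,r)$ and $d(\phi(z),\phi(x))\ge r'$ whenever $d(z,x)=r$, then $\phi(B(x,r))\supset B(\phi(x),r')$ by connectedness. This remark justifies all the compositions with inverse maps below.

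\subsection{Almost affine charts}

\begin{defi}[$\ep$-charts]
A Lipschitz map $u:B(x,r)\to\R^k$ is \emph{$\ep$-affine} if $(u\circ\gamma)'$ has essential oscillation at most $\ep$ for every unit speed minimizing geodesic $\gamma$ in the ball. An \emph{$\ep$-chart} is an open $\ep$-affine map $\sigma:B(x,r)\to\R^N$ such that
$\big||\sigma(y)-\sigma(z)|-d(y,z)\big|\le\ep\, d(y,z)$ for all $y,z$.
\end{defi}

Recall that points $a_1^\pm,\dots,a_N^\pm$ form a $\delta$-strainer at $z$ if the comparison angles satisfy $\tilde\measuredangle a_j^+za_j^->\pi-\delta$ and $\tilde\measuredangle a_j^\pm za_k^\pm>\pi/2-\delta$ for $j\ne k$.

\begin{lemma}\label{strain}
Let $s\le\delta\le\delta(N)$. If points $a_j^\pm$ at distance at least $s/\delta$ from $x$ form a $\delta$-strainer at every point of $B(x,2s)$, then $\sigma=(d(a_j^+,\cdot))_j$ is a $C\delta$-chart on $B(x,s)$.
\end{lemma}

\begin{proof}
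Along a geodesic in $B(x,2s)$, the derivatives of $d(a_j^+,\cdot)$ and $d(a_j^-,\cdot)$ are nonincreasing up to an error $C\delta$. By the first variation formula their sum is at most $C\delta$ in absolute value. Hence $\sigma$ is $C\delta$-affine. At a regular point the directions to the $a_j^+$ are orthonormal up to $C\delta$, so $\sigma$ has initial speed $1\pm C\delta$ along any geodesic issuing from it. This gives the distance estimate, since regular points are dense. The map is open by \cite[\S5]{BGP}.
\end{proof}

\begin{lemma}\label{lin}
There are $\ep_0,C>0$, depending only on $N$, with the following property. Let $\sigma$ be an $\ep$-chart on $B(x,r)$, $\ep\le\ep_0$, and let $u$ be an $\ep'$-affine function on this ball. Then there is a linear function $\ell$ with $|\ell|\le C\operatorname{osc}(u)/r$ and
$$\Lip(u-\ell\circ\sigma)\le C(\ep'+\ep|\ell|)\qquad\text{on }B(x,r/C).$$
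\end{lemma}

\begin{proof}
Let $a_j=\sigma^{-1}(\sigma(x)+re_j/4)$. Choose $\ell$ and a constant $c_0$ so that $w=u-\ell\circ\sigma-c_0$ vanishes at $x$ and at the $a_j$. Then $w$ is $\ep''$-affine, with $\ep''=\ep'+\ep|\ell|$. Let $K$ be the essential supremum of $|\nabla w|$ on $B(x,cr)$, with $c$ small. At almost every $y$ in this ball, $d\sigma$ maps the directions $\xi_j$ from $y$ to the $a_j$ close to the $e_j$, so they form an almost orthonormal basis. Moreover $|dw(\xi_j)|\le|w(y)|/d(y,a_j)+\ep''\le CcK+\ep''$. Thus $K\le C\ep''$.
\end{proof}

In particular, two $\ep$-charts differ on a smaller ball by a linear map, up to a $C\ep$-Lipschitz error.

\subsection{Definition and properties of tame embeddings}
The exponent $\alpha\in(0,1)$ below is fixed in Section~\ref{sec:3}. It depends only on $p$ and on an upper bound for the dimensions considered.

\begin{defi}[Tame embeddings]
An embedding $\phi$ is \emph{$\ep$-flat} on $B(x,s)$ if there are an $\ep$-chart $\sigma$ on $B(x,s)$, an $\ep$-chart $\sigma'$ on a ball centred at $\phi(x)$ and containing $\phi(B(x,s))$, and a linear map $\ell$, such that $\Lip(\sigma'\circ\phi-\ell\circ\sigma)\le\ep$.

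An $L$-embedding $\phi$ of a bounded open set $U$ is \emph{$L$-tame} if there is $G:U\to[1,\infty]$ with $\|G\|_{L^p(U)}\le L$ such that $\phi$ is $(sG(x))^\alpha$-flat on $B(x,s)$ whenever $(sG(x))^\alpha\le\ep_0$ and $B(x,Ls)\subset U$. It is \emph{$L$-tame at scale $r$} if it is $L$-tame after all distances are divided by $r$.
\end{defi}

A compactly supported homeomorphism of $\R^N$ is called tame if it is tame on a given ball containing its support.

\begin{lemma}\label{calc}
The following hold, with constants that depend only on those of the data.
\begin{itemize}
\item[(a)] Restrictions, inverses and compositions of tame embeddings are tame, and so are their products with the identity of a bounded open subset of $\R^m$. Smooth embeddings between manifolds are tame on relatively compact sets.
\item[(b)] If $X_i\to X$, a limit of uniformly tame embeddings $\phi_i:U\to X_i$ is tame.
\item[(c)] Let $\phi$ be an $L$-embedding of $U$, and let $0\le r\le1$ be a $1$-Lipschitz function with $\int_{B(U,1)}r^{-p}\le L$. If $\phi$ is $L$-tame at scale $r(z)$ on $B(z,r(z))\cap U$ whenever $r(z)>0$, then $\phi$ is tame.
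\item[(d)] If $h:U\subset\R^N\to\R^N$ is tame, $\zeta\in C_c^\infty(U)$ and $\Lip(\zeta(h-\id))\le1/2$, then $\id+\zeta(h-\id)$ is tame.
\end{itemize}
\end{lemma}

\begin{proof}
A bounded loss in $\ep$ or in the radius is absorbed by multiplying $G$ by a constant. By Lemma~\ref{lin}, changing the charts in the definition of flatness causes only such a loss. So we can take $G_{\phi\circ\psi}=C(G_\psi+G_\phi\circ\psi)$ and $G_{\phi^{-1}}=CG_\phi\circ\phi^{-1}$. Products of charts are charts, and normal coordinates are $Cs$-charts on balls of radius $s$. This gives (a). For (d), note that $\nabla\zeta$, $\zeta$ and $h-\id$ oscillate by at most $Cs$ on a ball of radius $s$.

For (b), the $\phi_i$ map balls onto sets containing balls of comparable radius, so their limit is open and injective. A limit of $\ep$-charts is an $\ep$-chart, because every interior subsegment of a geodesic is a limit of geodesics. Take $G=C\liminf G_i$ and use Fatou's lemma.

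For (c), cover $U\cap\{r>0\}$ by balls $B(z_a,r_a/4)$, $r_a=r(z_a)$, with bounded overlap. Let $G_a$ be the corresponding functions, so that $\int G_a^p\le L^pr_a^{N-p}$. Take $G=CL/r+\sum_aG_a1_{B(z_a,r_a/4)}$, and note that $\sum_ar_a^{N-p}\le C\int r^{-p}$.
\end{proof}

\section{Tame charts and Sobolev charts}\label{sec:3}

\subsection{Charts at most points and scales}

\begin{prop}\label{most}
There is $\alpha_0=\alpha_0(N,p)>0$ with the following property. In every space there is a function $G\ge1$ with $\|G\|_{L^p(B(x,1))}\le C$ such that $B(y,s)$ carries an $(sG(y))^{\alpha_0}$-chart whenever $y\in B(x,1)$ and $(sG(y))^{\alpha_0}\le\ep_0$.
\end{prop}

\begin{proof}
We choose $\eta$ small and then $\delta$ small, depending on $N,p$. Call $B(x,r)$ \emph{admissible} if $r\le\delta$ and $B(x,r/\delta)$ carries a $\delta$-chart.

\emph{Step 1: one admissible ball.} By \cite[\S3]{BNS} there is a harmonic map $u:B(x,10r)\to\R^N$, with $|\nabla u|\le C$, whose Gram matrix $H=(\langle\nabla u_a,\nabla u_b\rangle)$ satisfies
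$$\fint|H-I|+r^2\fint|\hes u|^2\le\Psi,$$
where $\Psi\to0$ as $\delta\to0$. Set $\beta(y,s)^2=s^2\fint_{B(y,s)}|\hes u|^2$. Call $y\in B(x,r)$ \emph{typical} if $\beta(y,s)^2\le\eta(s/r)^{2-p}$ for all $s\le r$. By Vitali's lemma, the other points are covered by admissible balls whose radii satisfy
\begin{equation}\label{pack}
\sum_ar_a^{N-p}\le C\Psi\eta^{-1}r^{N-p}\le r^{N-p}/2.
\end{equation}

Let $y$ be typical and $s\le r/10$, and put $\beta=(s/r)^{1-p/2}$. By \eqref{boch}, the Poincar\'e inequality and summation over dyadic scales, the average of $H$ on $B(y,3s)$ is close to $I$. Composing $u$ with a linear map of bounded norm, we get $U$ whose Gram matrix $H_U$ satisfies $\fint_{B(y,3s)}(|H_U-I|+s|\hes U|)\le C\beta$.

Let $a,b\in B(y,s)$ and $0<\tau<1/10$. Consider the optimal geodesic plan between the normalized volumes of $B(a,\tau s)$ and $B(b,\tau s)$. Its interpolating densities are at most $C(\tau s)^{-N}$ \cite{Ra}. Along it, the second derivative of $U\circ\gamma$ is $\hes U(\dot\gamma,\dot\gamma)$ \cite{GT}. Also $\big||dU(\dot\gamma)|-|\dot\gamma|\big|\le C|H_U-I||\dot\gamma|$, since tangent spaces have dimension $N$. Averaging over the plan gives
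$$\big||U(a)-U(b)|-d(a,b)\big|\le C(\tau+\tau^{-N}\beta)s.$$
Optimizing in $\tau$, we see that $U$ has distortion at most $\lambda s$ on $B(y,s)$, where $\lambda=C\beta^{1/(N+1)}$.

Suppose that $\lambda$ is small. Read in the $\delta$-chart, $U$ is uniformly close to an isometry, so its image contains $B(U(y),s/2)$ by degree theory. Preimages of the points $U(y)\pm se_j/3$ form a $C\lambda^{1/2}$-strainer at every point of $B(y,2\lambda s)$. By Lemma~\ref{strain}, $B(y,\lambda s)$ carries a $C\lambda^{1/2}$-chart. As $\lambda$ is a constant times a power of $s/r$, the conclusion holds at $y$ with $G(y)=C/r$, for a suitable $\alpha_0$.

\emph{Step 2: iteration.} Repeat Step 1 in the balls of \eqref{pack}, and so on. The sum of $r_a^{N-p}$ over the $k$-th generation is at most $2^{-k}r^{N-p}$. Hence almost every point is typical in some ball. We obtain $G$ on $B(x,r)$ with $\int G^p\le Cr^{N-p}$.

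\emph{Step 3: covering.} Li and Naber \cite{LN} prove that, for each $\ep$, the points $y\in B(x,2)$ such that $B(y,s)$ is not $\ep s$-close to a ball in a product $\R^{N-1}\times Y$ have measure at most $C(N,\ep)s^2$. A noncollapsed limit that splits off $\R^{N-1}$ near a point is Euclidean on a definite ball around it, because it has no boundary. By compactness and Lemma~\ref{strain}, for small $\ep$ the remaining points carry a $\delta$-chart on $B(y,cs)$.

Let $R(y)$ be the supremum of the radii $s\le\delta$ such that $B(y,s)$ carries a $\delta$-chart. This function is $1$-Lipschitz and $|\{R<s\}\cap B(x,2)|\le Cs^2$, so $\int_{B(x,2)}R^{-p}\le C$. Cover $B(x,1)\cap\{R>0\}$ by admissible balls $B(y,\delta R(y)/2)$ with bounded overlap, and apply Step 2.
\end{proof}

We now fix $\alpha=1/(6+2/\alpha_0)$, using the smallest $\alpha_0$ among the dimensions considered.

\begin{lemma}\label{base}
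There is $\delta_0=\delta_0(N)$ such that, if $B(x,1)$ carries a $\delta_0$-chart $\sigma$, then $B(x,1/2)$ admits an $L$-tame embedding in $\R^N$, with $L=L(N,p)$.
\end{lemma}

\begin{proof}
Let $\delta_{j+1}=\delta_j^2$. Let $R_j(y)$ be the supremum of the radii $s\le1$ such that $B(y,s)$ carries a $\delta_j$-chart, and put $r_j=\delta_j^2R_j$. Then $R_j$ is $1$-Lipschitz and $r_{j+1}\le\delta_j^2r_j$. By Proposition~\ref{most}, $R_j\ge c\delta_j^{1/\alpha_0}/G$.

Starting with $u_0=\sigma$, and shrinking the ball slightly at each step, we construct maps $u_j$ such that
$$u_j\text{ is $K\delta_j$-affine on each }B(y,\delta_jr_j(y)),\qquad\Lip(u_{j+1}-u_j)\le CK\delta_j,$$
where $K$ and $C$ depend only on $N$. Given $u_j$, cover $\{r_{j+1}>0\}$ by balls $B(y_a,s_a)$, $s_a=r_{j+1}(y_a)$, whose doubles have bounded overlap. Choose $\delta_{j+1}$-charts $\sigma_a$ on $B(y_a,s_a/\delta_{j+1})$, and a partition of unity $(\chi_a)$ made of smooth functions of these charts. Lemma~\ref{lin} gives affine maps $\ell_a$ such that $u_j-\ell_a\circ\sigma_a$ vanishes at $y_a$ and is $CK\delta_j$-Lipschitz on $B(y_a,10s_a)$. Set
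$$u_{j+1}=\sum_a\chi_a\,\ell_a\circ\sigma_a\quad\text{on }\{r_{j+1}>0\},\qquad u_{j+1}=u_j\quad\text{elsewhere}.$$
Then $|u_{j+1}-u_j|\le CK\delta_jr_{j+1}$, and the Lipschitz estimate follows. In particular $\Lip u_j\le2$ for all $j$, if $\delta_0$ is small. Near $y_a$, the map $u_{j+1}$ is a smooth function of a bounded number of the $\sigma_b$, with first derivatives at most $C(N)$ and second derivatives at most $C(N)/s_a$. So it is $K\delta_{j+1}$-affine on balls of radius $\delta_{j+1}r_{j+1}$, for a suitable $K=K(N)$.

The limit $u$ is a perturbation of $\sigma$ with small Lipschitz constant, hence an embedding. It is $C\delta_j$-affine on the ball of centre $y$ and radius $c\delta_j^{3+1/\alpha_0}/G(y)$. Given $s$, take the last $j$ for which this radius is at least $s$. Then $\delta_j\le C(sG(y))^\alpha$, and Lemma~\ref{lin} shows that $u$ is tame.
\end{proof}

\begin{lemma}\label{radial}
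Let the space $Z$ be a cone. A map $\Lambda(z)=\lambda(|z|)z$, where $t\mapsto t\lambda(t)$ is smooth and positive with positive derivative, is tame on every annulus $\{a<|z|<b\}$, $a>0$.
\end{lemma}

\begin{proof}
Let $\sigma$ be an $\ep$-chart on $B(z,s)$ with $s\le\ep$. Composing with a dilation, assume that $\lambda(|z|)=1$. We work on a ball $B(z,s/C)$. The function $|\cdot|$ is $Cs$-affine, so by Lemma~\ref{lin} it equals $\langle e,\sigma\rangle$ up to a $C\ep$-Lipschitz error, for a unit vector $e$. Hence the radial derivative of $\sigma$ is within $C\sqrt\ep$ of $e$.

For a constant $\mu$ with $|\mu-1|\le s/C$, the map $w\mapsto\sigma(\mu w)-\sigma(w)$ is therefore $C\ep$-affine, with oscillation at most $C\sqrt\ep s$. By Lemma~\ref{lin} it is $C\sqrt\ep$-Lipschitz on a smaller ball. Varying first the point and then the factor, we get
$$\sigma(\Lambda w')-\sigma(\Lambda w)=\sigma(w')-\sigma(w)+\lambda'(|z|)|z|\,(|w'|-|w|)\,e+O\big(\sqrt\ep\,d(w,w')\big).$$
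So $\Lambda$ is $C\sqrt\ep$-flat there. We conclude by Proposition~\ref{most}, since $\alpha\le\alpha_0/2$.
\end{proof}

\subsection{Sobolev approximation}

\begin{prop}\label{sob}
Let $F:B(x,1)\to\R^N$ be $L$-tame, $1<q<p$ and $\ep>0$. There are $\tilde F$ and maps $F_k$, converging uniformly to $\tilde F$ on $B(x,1/2)$, such that on this ball $|\nabla(\tilde F-F)|\le\ep$ and
$$|\nabla F_k|\le C,\quad|\Delta F_k|\le C2^k,\quad\|\nabla(F_k-\tilde F)\|_2\le C2^{-k/2},\quad\|\hes F_k\|_q\le C.$$
The constant $C$ may also depend on $L,q,\ep$.
\end{prop}

\begin{proof}
Let $u$ be a compactly supported Lipschitz function that equals a component of $F$ on $B(x,3/4)$. Let $P_t$ be the heat semigroup, $r_j=2^{-j}$ and $w_j=P_{r_j^2}u-P_{4r_j^2}u$. Then
$$|w_j|\le Cr_j,\qquad|\nabla w_j|\le C,\qquad|\Delta w_j|\le C/r_j.$$
Choose $\theta<1$ with $p\theta>q$, and set $Y_j=\{y\in B(x,2/3):G(y)\le r_j^{-\theta}\}$.

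We claim that, for some $\gamma>0$ and all large $j$,
\begin{equation}\label{small}
|w_j|\le Cr_j^{1+\gamma},\qquad|\nabla w_j|\le Cr_j^\gamma\qquad\text{on }B(Y_j,3r_j).
\end{equation}
Let $y\in Y_j$ and $s=r_j^{(1+\theta)/2}$. Then $F$ is $r_j^\gamma$-flat on $B(y,s)$, with $\gamma=\alpha(1-\theta)/2$. In the corresponding chart, the metric is Euclidean and $du$ is constant, up to errors $Cr_j^\gamma$. Hence
$$\Big|\int\langle\nabla u,\nabla\varphi\rangle\Big|\le Cr_j^\gamma\int|\nabla\varphi|$$
for Lipschitz functions $\varphi$ supported in $B(y,s/C)$. Now $w_j(z)=\int_{r_j^2}^{4r_j^2}\int\langle\nabla p_t(z,\cdot),\nabla u\rangle\,dt$, where $p_t$ is the heat kernel. Cut off $p_t$ at scale $s$. As $s/r_j$ is a negative power of $r_j$, the Gaussian tails are negligible, and the first bound holds on a ball of radius comparable to $s$. The same bound holds for $w_j'=P_{r_j^2/2}u-P_{7r_j^2/2}u$. Since $w_j=P_{r_j^2/2}w_j'$, the gradient bound for the kernel gives the second.

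Choose $0\le\chi_j\le1$, equal to $0$ on $B(Y_j,r_j)$ and to $1$ outside $B(Y_j,2r_j)$, with $r_j|\nabla\chi_j|+r_j^2|\Delta\chi_j|\le C$. On $B(x,1/2)$ set
$$\tilde u=u-\sum_{j\ge j_0}(1-\chi_j)w_j=P_{4r_{j_0}^2}u+\sum_{j\ge j_0}\chi_jw_j.$$
By \eqref{small}, $|\nabla(\tilde u-u)|\le Cr_{j_0}^\gamma$, which is small for large $j_0$. Let $u_k$ be the partial sums of the second series. They equal $P_{r_k^2}u-\sum_{j_0\le j\le k}(1-\chi_j)w_j$, so they are uniformly Lipschitz.

Let $\zeta$ be a cut-off function with bounded Laplacian, supported in $B(x,2/3)$ and equal to $1$ on $B(x,1/2)$. The function $\zeta\chi_jw_j$ has gradient at most $C$ and Laplacian at most $C/r_j$. It vanishes outside $\{G>r_j^{-\theta}\}$, a set of measure at most $Cr_j^{p\theta}$. By \eqref{boch} and H\"older's inequality,
$$\|\nabla(\zeta\chi_jw_j)\|_2\le Cr_j^{1/2},\qquad\|\hes(\zeta\chi_jw_j)\|_q\le Cr_j^{p\theta/q-1}.$$
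Both bounds are summable.
\end{proof}

\section{Extension of tame embeddings}

The \emph{displacement} of a map $h$ is $\sup d(h(z),z)$. The next lemma is proved in the appendix. The restriction $i\ge1$ is essential to that proof.

\begin{lemma}[Handle lemma]\label{handle}
Write $\R^N=\R^m\times\R^i$ with $i\ge1$. There are $a,A>0$ with the following property. Let $h$ be an $L$-tame embedding of $B^m(A)\times B^i(A)$, equal to the identity where $|y|\ge1/2$, with displacement $\delta\le\delta(N)$. Then $h$ agrees on $B^m(a)\times B^i(A)$ with an $L'$-tame homeomorphism of $\R^N$, compactly supported in the domain of $h$, with displacement at most $\ep(\delta)$. Here $L'$ depends only on $L$, and $\ep(\delta)\to0$ as $\delta\to0$, independently of $L$.
\end{lemma}

\begin{prop}\label{ext}
Fix $R>0$ and $0<\sigma<\mu/100$. Let $K\subset B(0,R)\subset\R^N$ be compact. Let $P$ be a $10\sigma$-separated set that meets $B(z,\mu/10)$ for every $z\in K$. Let $h$ be an $L$-tame embedding of $B(K,\mu)$, equal to the identity at the points of $B(P,\sigma)$, with displacement $\delta\le\delta(R,\mu,\sigma)$.

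Then there is an $L'$-tame homeomorphism $g$, supported in $B(K,\mu)$, with $g=h$ on $K$, $g=\id$ on $B(P,\sigma/4)$, and displacement at most $\ep(\delta)$. Here $L'=L'(L,R,\mu,\sigma)$, and the function $\ep(\delta)$ tends to $0$ with $\delta$ and depends only on $R,\mu,\sigma$.
\end{prop}

\begin{proof}
Move the points of $P$ to the nearest points of a cubical lattice of mesh $\sigma/(10N)$. Let $K'$ be the union of the lattice cubes meeting $\bar B(K,\mu/4)$. Only finitely many configurations occur, so we may consider a fixed one.

Let $D$ be the union of those balls $\bar B(w,\sigma/2)$, $w\in P$, that meet $K'$. Choose a small compact smooth neighbourhood $W$ of $K'\cup D$, and an open set $U\supset W$ contained in $B(K,\mu)$ and disjoint from the other such balls. Each component of $W$ meets $D$. Therefore $W$ is obtained from a slight enlargement of $D$ by attaching handles of index $i\ge1$.

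We make $h$ equal to the identity near these handles, one at a time. Suppose that $h=\id$ on a fixed neighbourhood of the union $W'$ of $D$ and the earlier handles. Choose smooth coordinates $B^m(A)\times B^i(A)$ in $U\setminus W'$ such that $h=\id$ where $|y|\ge1/2$, and such that $B^m(a)\times B^i(A)$ contains the part of the next handle outside that neighbourhood. Let $g'$ be given by Lemma~\ref{handle}, and replace $h$ by $g'^{-1}\circ h$. At the end $h=\id$ on $W$, and $g$ is the composition of the maps $g'$.
\end{proof}

The balls on which $h$ is the identity are provided by the next lemma. Here the required displacement does depend on $L$.

\begin{lemma}\label{zero}
Given a ball $B\subset\R^N$ and $k,L$, there are $\sigma,\delta,L'>0$ with the following property. If $h_1,\dots,h_k$ are $L$-tame embeddings of $B$ with displacement at most $\delta$, there are a ball $B(w,20\sigma)\subset B$ and $L'$-tame homeomorphisms $g_j$, supported in $B(w,2\sigma)$, such that $g_j=h_j$ on $B(w,\sigma)$. The displacement of $g_j$ is at most that of $h_j$.
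\end{lemma}

\begin{proof}
By Chebyshev's inequality there is $w\in\frac12B$ with $G_{h_j}(w)\le C$ for all $j$. So, for small $\sigma$, each $h_j$ is affine on $B(w,2\sigma)$ up to a $\frac1{100}$-Lipschitz error. If $\delta\ll\sigma$, then $\Lip(h_j-\id)\le1/10$ on this ball. Cut off $h_j-\id$ and apply Lemma~\ref{calc}(d).
\end{proof}

\begin{cor}\label{ext2}
Let $U\subset\R^N$ be open and $K\subset U$ compact. If $L$-tame embeddings $h_i$ of $U$ converge to the inclusion, then for large $i$ they agree on $K$ with $L'$-tame homeomorphisms, supported in $U$ and converging to the identity. Here $L'=L'(K,U,L)$.
\end{cor}

\begin{proof}
Apply Lemma~\ref{zero} in finitely many disjoint small balls, sufficiently dense near $K$. Compose $h_i$ with the inverses of the resulting maps, and apply Proposition~\ref{ext}.
\end{proof}

\section{Tame charts on Riemannian manifolds}

For a pointed manifold, let $\Lambda(M,x)$ be the infimum of the numbers $L$ such that $B(x,1/L)$ admits an $L$-tame embedding in $\R^N$.

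\begin{defi}[Good and bad points]
A point $x$ of a space $X$ is \emph{bad} if $(X,x)$ is a limit of pointed manifolds with $\Lambda(M_i,x_i)\to\infty$. Otherwise it is \emph{good}.
\end{defi}

The goal of this part is to prove the following result.

\begin{thm}\label{tame}
Every point is good. Equivalently, $\Lambda(M,x)\le L(N,p,v)$ whenever $|B(x,1)|\ge v$.
\end{thm}

\subsection{Stability near good points}

\begin{lemma}\label{stab}
Let $X$ be smoothable, and let $K\subset X$ be a compact set of good points. Then each point of $K$ has a neighbourhood that embeds tamely in $\R^N$.

Moreover, let $A$ be a compact set, possibly empty, with a neighbourhood $V$, and let $L>0$. There is $L'$ with the following property. For every sequence of manifolds $M_i\to X$, and all $L$-tame embeddings $V\to M_i$ converging to the identity, there are, for large $i$, $L'$-tame embeddings of a fixed neighbourhood of $K\cup A$ that agree with them on $A$ and converge to the identity.
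\end{lemma}

\begin{proof}
Let $x\in K$. There is $L_x$ that bounds $\Lambda$ for all pointed manifolds close to $(X,x)$. Given $M_i\to X$, restrict the inverses $\psi_i$ of the corresponding charts to a fixed Euclidean ball. By Lemma~\ref{calc}(b), a subsequence converges to a tame embedding $\psi$, whose image contains a ball $B_x$ of definite radius about $x$. The maps $\psi_i\circ\psi^{-1}$ converge to the identity on $B_x$. Their constant depends only on $L_x$, and not on the subsequence. Therefore such maps exist for all large $i$.

We glue finitely many of them to the given maps. Suppose that $\phi_i$ is defined near a compact set $K_1$, and that $\phi_i'$ is defined on $B_x$, which contains a compact set $K_2$. Take compact neighbourhoods $K_1^+,K_2^+$ within the domains. By Corollary~\ref{ext2}, applied in a tame chart of $B_x$, the map $\phi_i'^{-1}\circ\phi_i$ agrees on $K_1^+\cap K_2^+$ with a uniformly tame homeomorphism $g_i$ converging to the identity. Use $\phi_i$ on $K_1^+$ and $\phi_i'\circ g_i$ on $K_2^+$. On a smaller neighbourhood of $K_1\cup K_2$ this map is injective at a definite scale, and it converges to the identity. So it is an embedding for large $i$, and it is uniformly tame by Lemma~\ref{calc}(c).
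\end{proof}

We also use the lemma in the following form, obtained by contradiction. There is $L=L(X,K)$ such that, for each $\ep$, every sufficiently fine approximation from $X$ to a manifold is $\ep$-close near $K$ to an $L$-tame embedding. For a larger compact set $K'$ of good points, this embedding can be taken to extend to $K'$, with a larger constant but with the same constant on the interior of $K$.

\subsection{Two uses of convex sets}
We recall a construction of Perelman \cite[3.6]{Morse}, in the form given by Kapovitch \cite[Lemma~4.2]{Kreg}. Let the space $Z$ be a cone, and let $b>0$. There are $a,\lambda>0$ such that every pointed manifold $(M,o)$ sufficiently close to $(Z,0)$ carries near $o$ a $1$-Lipschitz, $(-\lambda)$-concave function $h$ for which $\{h\ge0\}$ is compact and
\begin{equation}\label{conc}
B(o,10a)\subset\{h\ge\lambda\}\subset\{h\ge0\}\subset B(o,b/100).
\end{equation}
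By the smoothing theorem of Greene and Wu \cite{GW}, we may take $h$ smooth. Then $\{h\ge0\}$ is diffeomorphic to a closed ball.

\begin{lemma}\label{factor}
Let $\R\times Y$, with $\dim Y\ge2$, have Euclidean volume growth and be a limit of manifolds whose lower curvature bounds tend to $0$. Then $Y$ is such a limit too.
\end{lemma}

\begin{proof}
Let $(M_i,o_i)$ be the given sequence, and fix $R$. Apply \eqref{conc} to the asymptotic cone of $\R\times Y$ and rescale. For large $i$ we get uniformly Lipschitz and uniformly strictly concave functions $h_i$, with $h_i\ge1$ on $B(o_i,R)$ and $\{h_i\ge0\}$ compact of bounded diameter.

Normalized distance functions $b_i$ from suitable distant points converge to the coordinate $t$ on $\R$, and are $o(1)$-concave on bounded sets. If $\ep_i\to0$ slowly, then $\min(h_i,b_i+\ep_ih_i)$ is strictly concave. Smooth it as in \cite{GW}, and let $N_i$ be its zero set. By the Gauss equation, $N_i$ is a closed manifold with the same lower curvature bound as $M_i$.

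The convex sets bounded by $N_i$ subconverge to $\{h\ge0,\ t\ge0\}$, where $h=\lim h_i$. Their boundaries then converge for the intrinsic metrics \cite[Theorem~1.2]{Pe1}. The limit boundary contains $\{0\}\times B_Y(R)$. Let $R\to\infty$ and take a diagonal sequence.
\end{proof}

The next argument is of the type used in Schoenflies theorems, compare \cite{GV}.

\begin{lemma}\label{fill}
Let the space $Z$ be a cone, and let $0<b<1$. There are $a,\delta>0$ with the following property. Let $e$ be a tame embedding of $\{a<|z|<3\}$ in a manifold, $\delta$-close to a $\delta$-approximation $(Z,0)\to(M,o)$. Then there is a tame embedding of $B(0,3)$ that agrees with $e$ where $|z|\ge b$ and maps $B(0,b)$ into $B(o,2b)$.
\end{lemma}

No bound on its constant is claimed.

\begin{proof}
Take $a$ and the smooth ball $D=\{h\ge0\}$ from \eqref{conc}, and take $\delta\ll a$. For $t\ge3a$ put $W_t=B(o,2a)\cup e(\{a<|z|<t\})$. Choose a radial map $\tau$ as in Lemma~\ref{radial} such that $\tau z=z$ for $|z|\le3a$, and
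$$|\tau z|<4a\ \text{ for }|z|\le b/10,\qquad|\tau z|\le|z|/2\ \text{ for }|z|\ge b/10,\qquad\tau z=z/2\ \text{ for }|z|\ge b.$$
Extend $e\tau e^{-1}$ by the identity to an embedding of $W_3$. Choose a diffeomorphism $\varrho$, supported in the interior of $D$, that maps $W_{4a}$ into a small coordinate ball $V\subset B(o,a/2)$ centred at $o$, and that is the homothety of ratio $1/2$ on $V$.

Let $T=\varrho\circ e\tau e^{-1}$. Then $T(e(z))=e(z/2)$ for $|z|\ge b$, some iterate of $T$ maps $W_3$ into $V$, and $T$ is the homothety on $V$. Define $H(0)=o$ and
$$H(z)=T^j(e(2^jz))\qquad\text{whenever }j\ge0\text{ and }b/2\le2^j|z|<3.$$
This is well defined. It maps the dyadic annuli of $B(0,1)$ homeomorphically onto the disjoint sets $T^j(W_1\setminus W_{1/2})$, which exhaust $W_1\setminus\{o\}$. It is tame on every annulus. Near $0$ it satisfies $H(z/2)=H(z)/2$ in the coordinates of $V$. So it is an embedding, uniformly tame at scale $|z|$ near $z$. Since $|z|^{-p}$ is integrable, Lemma~\ref{calc}(c) applies.
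\end{proof}

\subsection{Necks}
We use the following variant of the volume ratio:
$$\Theta(x,s)=s^{-2N-1}\iint_{B(x,s)\times B(x,s)}d(y,y')\,dy\,dy'.$$
It is continuous under convergence of spaces.

Let $E:(Y,y)\to(Y',y')$ be a noncontracting map that preserves the distance to the base point. Its inverse extends to a $1$-Lipschitz surjection from a closed subset of $Y'$ onto $Y$, which does not increase distances or volumes. Hence $\Theta(y',s)\ge\Theta(y,s)$. If equality holds for all $s$, that subset has full measure and distances are preserved. So we have
\begin{equation}\label{rigid}
\Theta(y',s)\le\Theta(y,s)\text{ for all }s\quad\Longrightarrow\quad E\text{ is an isometry onto }Y'.
\end{equation}

The same comparison, applied to the contraction along geodesics towards $x$, shows that $\Theta(x,s)\ge(1-C\kappa r^2)\Theta(x,r)$ when $s\le r$, the curvature is at least $-\kappa$ and $\kappa r^2\le1$. The \emph{density} $\Theta(x)=\lim_{s\to0}\Theta(x,s)$ is thus lower semicontinuous. It equals the density of the tangent cone at its vertex.

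Consider a cone $Z=\R^m\times Z_0\ne\R^N$, where $Z_0$ contains no line. As there is no boundary, $\dim Z_0\ge2$. We write $z=(t,y)$, call $\R^m\times\{0\}$ the \emph{axis}, and put $\theta=\Theta(0)$. Every point has density at least $\theta$. If a point off the axis had density $\theta$, then \eqref{rigid}, applied to the logarithm at that point, would make $Z$ isometric to a cone splitting off $\R^{m+1}$. By homogeneity and semicontinuity, there is therefore $\eta_0>0$ such that
\begin{equation}\label{gap}
\Theta(z)\ge\theta+\eta_0\quad\text{off the axis}.
\end{equation}

\begin{lemma}\label{neck}
Let $(M_i,o_i)\to(Z,0)$ be manifolds whose lower curvature bounds tend to $0$, and let $0<\delta<1/10$. For large $i$ there are a $1$-Lipschitz function $\rho=\rho_i$ on $B^m(3/\delta)$, with $0<\rho\le1$, and a map $f=f_i:B(0,3/\delta)\to M_i$, with $d(f(0),o_i)\to0$, having the following properties.
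\begin{itemize}
\item[(a)] If $|t|\le2$ and $\rho(t)\le s\le1$, then $f$ is a $\delta$-approximation from $(s^{-1}Z,(t,0))$ to $(s^{-1}M_i,f(t,0))$.
\item[(b)] If $|t_i|\le1$, every limit of $(\rho(t_i)^{-1}M_i,f(t_i,0))$ is a product $Y=\R^m\times Y_0$ with Euclidean volume growth, all of whose points have density greater than $\theta$. The limit of the approximations in (a) changes the $\R^m$ coordinate by at most $\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
Limits of maps are taken along an ultrafilter.

\emph{Step 1: canonical approximations.} Choose $R_i\to\infty$ so slowly that the approximations $Z\to M_i$ have distortion $o(1)$ on $B(0,2R_i)$, and the curvature is at least $-o(R_i^{-2})$. For a unit vector $\xi\in Z$, let $a_i(\xi)$ be the image of $R_i\xi$. For $x\in M_i$, let $E_x(s\xi)$ be the point at distance $s$ from $x$ on a chosen geodesic to $a_i(\xi)$. Let $\pi=\pi_i:M_i\to\R^m$ have the components $d(a_i(-e_j),\cdot)-R_i$.

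Suppose that $d(x_i,o_i)$ and $s_i$ are $o(R_i)$, and let $(Y,y)=\lim(s_i^{-1}M_i,x_i)$. Let $E:Z\to Y$ be the limit of the rescaled maps $E_{x_i}$. Let $b_\xi$ be the limit of the rescaled distance functions from $a_i(\xi)$, normalized to vanish at $y$. The comparison angle at $x_i$ between $a_i(\xi)$ and $a_i(\xi')$ tends to $\measuredangle(\xi,\xi')$, uniformly. By Toponogov's theorem, $E$ is noncontracting, preserves the distance to the base point, and satisfies
\begin{equation}\label{bus}
b_\xi(E(z))\ge-\langle z,\xi\rangle.
\end{equation}
In particular $\Theta(y,s)\ge\theta$ for all $s$. Taking $\xi=\pm e_j$, we see that $Y=\R^m\times Y_0$, that the rescaled and normalized maps $\pi_i$ converge to the projection $\pi$ onto $\R^m$, and that $\pi(E(t,y'))=t$. The maps $\pi_i$ are strainer maps, so they are uniformly co-Lipschitz on bounded sets \cite[\S5]{BGP}.

If $\Theta(y,s)\le\theta$ for all $s$, then $E$ is an isometry by \eqref{rigid}. The convergence is then locally uniform. Indeed, if $z_i\to z$, the limit $w$ of the images of $z_i$ satisfies $d(w,E(z'))\ge d(z,z')$ for all $z'$, so $w=E(z)$.

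\emph{Step 2: definition of $\rho$ and $f$.} Fix $\eta<\min(\eta_0/4,\delta/3)$. For $|t|\le1/\eta$ put
$$s(t)=\inf\{s>0:\ \Theta(x,s)\le\theta+\eta\text{ for some }x\in\bar B(o_i,2/\eta)\text{ with }\pi(x)=t\},$$
$$\rho(t)=\sup_{t'}\big(s(t')/\eta-\eta|t-t'|\big).$$
We have $s(t)>0$ because $M_i$ is smooth, and $\sup s\to0$ because $M_i\to Z$. So $\rho$ is positive, $\eta$-Lipschitz, and tends to $0$ uniformly. For large $i$, almost monotonicity gives points $x_t$ with $\pi(x_t)=t$ and
$$\Theta(x_t,s)\le\theta+2\eta\qquad\text{for }2\eta\rho(t)\le s\le\eta^{-2}.$$
By \eqref{gap}, $x_t$ tends to $(t,0)$ as $i\to\infty$. Set $f(t,y)=E_{x_t}(0,y)$.

\emph{Step 3: proof of (a).} We show that (a) holds if $\eta$ is small and $i$ is large, and that $\pi\circ f(t',y)$ is within $\delta s$ of $t'$ on the balls considered. Otherwise there are $\eta_j\to0$, indices $i_j$ as large as we wish, and $t_j,s_j$ for which this fails. Blow up at $x_{t_j}$ at scale $s_j$. The limit has $\Theta(y,s)\le\theta$ for all $s$, so $E$ is an isometry.

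Let $(t_j'-t_j)/s_j\to t'$. Then $\rho(t_j')\le2s_j$ for large $j$. We claim that $d(x_{t_j},x_{t_j'})=O(s_j)$. If not, blow up at the scale of this distance. The limit is again isometric to $Z$, and contains two distinct points of density $\theta$ with the same projection on $\R^m$. This contradicts \eqref{gap}.

So $x_{t_j'}$ converges to a point of density $\theta$, which must be $E(t',0)$. The maps $E_{x_{t_j'}}$ converge locally uniformly to an isometry $E'$ based at this point. The ray $E'(s\xi)$ has the form $E((t',0)+s\xi')$, and $b_\xi$ decreases along it with unit speed. By \eqref{bus}, $\xi'=\xi$. Hence the rescaled maps $f$ converge locally uniformly to $E$, a contradiction. We fix $\eta$ accordingly.

\emph{Step 4: proof of (b).} Only the assertion on densities remains. Choose $t_i'$ such that $\sigma_i=s(t_i')$ satisfies $\sigma_i/\eta-\eta|t_i-t_i'|\ge\rho(t_i)/2$. Then $\rho(t_i)\le2\sigma_i/\eta$ and $|t_i-t_i'|\le\sigma_i/\eta^2$.

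Let $w_i$ converge to a point $w\in Y$, and blow up at $w_i$ at scale $\sigma_i$. The limit splits off $\R^m$. Since $\pi_i$ is co-Lipschitz, there are points $w_i'$ with $\pi(w_i')=t_i'$ that converge to a translate of the base point. By the definition of $s(t_i')$, we have $\Theta(w_i',\sigma_i/2)>\theta+\eta$. Hence $\liminf\Theta(w_i,\sigma_i/2)\ge\theta+\eta$. As $\sigma_i/2\ge\eta\rho(t_i)/4$, monotonicity gives $\Theta(w)\ge\theta+\eta$.
\end{proof}

\subsection{Proof of Theorem \ref{tame}}
We argue by induction on $N$. Suppose that there is a bad point. Rescaling a manifold by a fixed factor preserves boundedness of $\Lambda$. So, by a diagonal argument, the tangent cone at a bad point is a limit of manifolds with $\Lambda\to\infty$ and lower curvature bounds tending to $0$. The cones with this property, and with density above a given positive number, form a compact set. Choose one, $Z=\lim(M_i,o_i)$, with the largest density $\theta$. Then
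$$\text{every point of density greater than $\theta$, in any space, is good.}$$
By Lemmas~\ref{strain} and~\ref{base}, $Z\ne\R^N$. Write $Z=\R^m\times Z_0$ as above. By \eqref{gap}, its points off the axis are good. We will show that $\Lambda(M_i,o_i)$ is bounded.

\smallskip
\emph{Step 1: a chart for $Z$.} If $m\ge1$, then $Z_0$ is smoothable by Lemma~\ref{factor}, and its points are good by induction. So a neighbourhood of its vertex embeds tamely in $\R^{N-m}$. If $m=0$, Lemmas~\ref{stab} and~\ref{fill} embed a neighbourhood of the vertex tamely in one of the $M_i$. In both cases, after a dilation, we obtain a tame, globally biLipschitz embedding $\kappa:B(0,3)\to\R^N$.

Let $\rho,f$ be given by Lemma~\ref{neck}, for a value of $\delta$ to be chosen, and put
$$r(t,y)=\max(\rho(t),|y|)/100.$$
After translating along the axis and dividing by $100r(z)$, the ball $B(z,10r(z))$ lies in $B(0,2)$. So $\kappa$ provides it with a chart $\kappa_z$ that is tame at scale $r(z)$, with a constant depending only on $Z$. Lemma~\ref{neck}(a) gives
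\begin{equation}\label{dist}
\big|d(f(z),f(z'))-d(z,z')\big|\le C\delta\max(r(z),d(z,z'))\qquad\text{on }B(0,2).
\end{equation}

Cover $\bar B(0,1)$ by balls $B(z_a,r_a)$, $r_a=r(z_a)$, centred in $\bar B(0,1)$, such that the balls $B(z_a,r_a/4)$ are disjoint. Colour them with $J=J(N)$ colours, so that the balls $B(z_a,10r_a)$ of each colour are disjoint. Fix $\tau>0$, small in terms of $J$ and $\kappa$. The remaining constants are chosen in the order $L_1,\sigma,\ep,\delta,L$.

\smallskip
\emph{Step 2: local embeddings.} We claim that there is $L_1=L_1(Z,\tau)$ such that, for every $\ep>0$, we can choose $\delta$ and $L$ with the following property. For large $i$ and every $z\in\bar B(0,1)$, with $r=r(z)$, there is an embedding $\chi_z:B(z,10r)\to M_i$ that is
\begin{itemize}
\item within $\ep r$ of $f$;
\item $L$-tame at scale $r$;
\item $L_1$-tame at scale $r$ on the part where $|y|>\tau r/100$.
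\end{itemize}

Let $\tau'=10^{-4}\tau$ and $A=\{|t|\le3,\ \tau'/2\le|y|\le3\}\subset Z$. By Lemma~\ref{stab}, every sufficiently fine approximation from $Z$ to a manifold is, near $A$, as close as we wish to a tame embedding whose constant depends only on $Z$ and $\tau$. If $z=(t,y)$ has $|y|\ge\rho(t)$, the claim follows from Lemma~\ref{neck}(a) with $s=|y|$.

If $|y|<\rho(t)$, it suffices to construct the embedding on $B((t,0),2\rho(t))$. Take $\delta$ small in terms of $\ep$, and suppose that no $L$ works. Then there is a sequence of indices $i$ and points $t_i$ along which the required constants tend to infinity. Rescale by $\rho(t_i)$, and pass to a limit $Y=\R^m\times Y_0$. Its points are good by Lemma~\ref{neck}(b).

The embeddings $\chi_i$ of a neighbourhood of $A$, given above, subconverge to a tame embedding $\chi$ in $Y$. The maps $\chi_i\circ\chi^{-1}$ converge to the identity. By Lemma~\ref{stab}, their restrictions to $\chi(A)$ extend to uniformly tame embeddings $\phi_i$ of the ball of radius $10$ in $Y$, converging to the identity.

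We now find a tame embedding $\psi:B(0,2)\to Y$, close to the limit of $f$, whose constant on $\{|y|>\tau'\}$ depends only on $Z$ and $\tau$.

If $m\ge1$, Lemma~\ref{neck}(b) shows that the limit of $f$ is close, on bounded sets, to the product of $\id_{\R^m}$ and an approximation $Z_0\to Y_0$. The errors tend to $0$ with $\delta$. By Lemma~\ref{factor}, $Y_0$ is a limit of manifolds. Apply Lemma~\ref{stab} to $Z_0$ and these manifolds, and pass to the limit. We get a tame embedding $\psi_0$ of $B_{Z_0}(0,3)$ in $Y_0$, close to that approximation, with a constant depending only on $Z_0$. Take $\psi=\id\times\psi_0$.

If $m=0$, choose $b\ll\min(\ep,\tau')$, and let $a$ be given by Lemma~\ref{fill}. As remarked after Lemma~\ref{stab}, we may assume that the $\chi_i$ are defined and uniformly tame near $A'=\{a\le|z|\le3\}$, with the same constant as before on the interior of $A$. We then take $\phi_i=\chi_i\circ\chi^{-1}$ on all of $\chi(A')$. For one large index $j$, fill in $\chi_j$ by Lemma~\ref{fill}, and compose with $\phi_j^{-1}$. This gives $\psi$, equal to $\chi$ where $|z|\ge b$.

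In both cases the maps $\phi_i\circ\psi$ are uniformly tame and, for small $\delta$, within $\ep/100$ of $f$. On $\{|y|>\tau'\}$ they equal $\chi_i\circ\chi^{-1}\circ\psi$, whose constant depends only on $Z$ and $\tau$. This contradiction proves the claim. We write $\chi_a=\chi_{z_a}$.

\smallskip
\emph{Step 3: making the local embeddings agree on small balls.} Choose a maximal disjoint family of balls $B(w,\tau r(w))$ centred in $B(0,2)$. Each contains a ball $B'$ of radius $\tau r(w)/10$ on which $|y|>\tau r(w)/5$. At most $J$ of the balls $B(z_a,9r_a)$ meet $B'$, and the corresponding $\chi_a$ are $L_1$-tame on $B'$. Select one of these maps, $\chi_*$. Apply Lemma~\ref{zero} to the maps $\chi_a^{-1}\circ\chi_*$, read in a chart $\kappa_z$ on a round ball inside $B'$. Compose each $\chi_a$ with the resulting homeomorphism.

In this way we obtain a set $P$, with one point in each $B'$, and a number $\sigma>0$, such that all the $\chi_a$ agree on $B(w',\sigma r(w'))$ for $w'\in P$. The number $\sigma$ depends on $Z,\tau,L_1$, but not on $\ep$ or $L$. This step requires only that $\ep$ be small in terms of the same data. The modified $\chi_a$ are uniformly tame at scale $r_a$, and within $C\ep r_a$ of $f$.

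\smallskip
\emph{Step 4: gluing.} Let $\lambda_j=2-j/J$, and let $U_j$ be the union of the balls $B(z_a,\lambda_jr_a)$ of colour at most $j$. We construct embeddings $\phi_j:U_j\to M_i$ that
\begin{itemize}
\item are uniformly tame at scale $r(z)$ near each $z$;
\item are within $\ep_jr$ of $f$;
\item agree with the $\chi_a$ on the balls $B(w',\sigma_jr(w'))$, $w'\in P$.
\end{itemize}
Here $\sigma_j$ depends only on $\sigma$, $j$ and $Z$. The number $\ep_j$ tends to $0$ with $\ep$ and $\delta$, independently of $L$. For $j=1$ we use the $\chi_a$.

Given $\phi_j$, let $V$ be the union of the balls $B(z_b,\lambda_{j+1}r_b)$ of colour at most $j$. For $a$ of colour $j+1$, put $K_a=\bar V\cap\bar B(z_a,3r_a)$. The embedding $\chi_a^{-1}\circ\phi_j$ is defined on $B(K_a,r_a/2J)$. It has displacement at most $C(\ep+\ep_j)r_a$, and is the identity on the balls around $P$. By the choice of $\tau$, the set $P$ is dense enough for Proposition~\ref{ext} to apply in the chart $\kappa_{z_a}$. We get a homeomorphism $g_a$, equal to $\chi_a^{-1}\circ\phi_j$ on $K_a$ and to the identity on smaller balls around $P$. Define
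$$\phi_{j+1}=\phi_j\ \text{ on }V,\qquad\phi_{j+1}=\chi_a\circ g_a\ \text{ on }B(z_a,\lambda_{j+1}r_a).$$
The definitions agree on overlaps. On $U_{j+1}\cap B(z_a,3r_a)$ the second formula holds throughout, which gives the local tameness. By \eqref{dist}, two points $z,z'$ with the same image satisfy $d(z,z')\le r(z)/10$. They then lie together in $V$ or in one of the balls $B(z_a,3r_a)$, so they coincide.

The displacements allowed in Proposition~\ref{ext} do not depend on $L$. So we can fix $\ep$ small enough for all $J$ steps, and only then choose $\delta$ and $L$ in Step 2.

Finally, $\phi=\phi_J$ is an embedding of $B(0,1)$ whose image contains $B(o_i,1/2)$. Since $r\ge|y|/100$ and $\dim Z_0\ge2>p$, the integral of $r^{-p}$ over $B(0,2)$ is bounded independently of $i$. By Lemma~\ref{calc}(c), $\phi$ is uniformly tame. The maps $\kappa\circ\phi^{-1}$ show that $\Lambda(M_i,o_i)$ is bounded, a contradiction. \qed

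\section{Alexandrov spaces}

\subsection{Sobolev charts}
In a biLipschitz chart $F$, the metric $(g_{ab})$ is the inverse of the almost everywhere defined matrix $g^{ab}=\langle\nabla F^a,\nabla F^b\rangle\circ F^{-1}$.

\begin{thm}\label{main}
Let $N\ge2$, $v>0$ and $1\le q<2$. There are $r,L>0$, depending only on $N,q,v$, with the following property. Let $X$ be a complete $N$-dimensional Riemannian manifold with sectional curvature at least $-1$, or a noncollapsed limit of such manifolds, and let $|B(x,1)|\ge v$. Then there is an $L$-biLipschitz homeomorphism $F$ from a neighbourhood of $x$ onto $B(0,r)\subset\R^N$, with $F(x)=0$, in which
$$L^{-2}\delta_{ab}\le g_{ab}\le L^2\delta_{ab},\qquad\|g_{ab}\|_{W^{1,q}(B(0,r))}\le L.$$
The transition maps between these charts are uniformly bounded in $W^{2,q}$.
\end{thm}

\begin{proof}
We may assume that $1<q<p<2$. Theorem~\ref{tame} gives a uniformly tame chart $F_0$ on a definite ball about $x$. For limit spaces, apply Lemma~\ref{calc}(b) to the inverse charts.

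After rescaling, let $F$ be the approximation of $F_0$ given by Proposition~\ref{sob}, with $\ep$ small in terms of the biLipschitz constant of $F_0$. Then $F\circ F_0^{-1}$ is a perturbation of the identity with small Lipschitz constant. So $F$ is a uniformly biLipschitz embedding on a definite ball, which we translate and restrict.

By \eqref{boch}, the functions $\langle\nabla F_k^a,\nabla F_k^b\rangle$ are bounded in $W^{1,q}$, and they converge in $L^2$ to $\langle\nabla F^a,\nabla F^b\rangle$. Sobolev spaces are preserved by biLipschitz maps, so $g^{ab}$ and $g_{ab}$ are bounded in $W^{1,q}$. For a second chart $F'$, the same argument applies to $\langle\nabla F^c,\nabla F'^a\rangle$. The derivatives of the transition map are $\sum_cg_{bc}\langle\nabla F^c,\nabla F'^a\rangle$, so they too are bounded in $W^{1,q}$.
\end{proof}

\begin{thm}\label{star}
Let $X$ be any $N$-dimensional Alexandrov space with curvature bounded below, $N\ge2$. Let $X^*$ be the open set of points with a $\delta_N$-strainer, where $\delta_N$ is a sufficiently small dimensional constant. For every $q<2$, the set $X^*$ has an atlas of biLipschitz charts in which the metric belongs to $W^{1,q}$, and whose transition maps belong to $W^{2,q}$.
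\end{thm}

\begin{proof}
After rescaling and passing to the double, we may assume that $X$ is a space in our sense. Lemmas~\ref{strain} and~\ref{base} give a tame chart near each point of $X^*$. We conclude as above.
\end{proof}

\subsection{Convergence}

\begin{thm}\label{conv}
Let $(M_i,x_i)\to(X,x)$ be a noncollapsing sequence of complete Riemannian manifolds with sectional curvature at least $-1$, and let $1<q<2$. Along a subsequence, the charts of Theorem~\ref{main} at $x_i$ converge to a biLipschitz chart of $X$ at $x$. The metrics of $M_i$, read in these charts, converge to the metric of $X$ weakly in $W^{1,q}$ and strongly in $L^s$ for every $s<\infty$. If $X$ is compact, then for large $i$ there are uniformly biLipschitz homeomorphisms $X\to M_i$ converging to the identity.
\end{thm}

\begin{proof}
By the Arzel\`a--Ascoli and Rellich theorems, the charts $F_i$ subconverge to a chart $F$, and the metrics $g_i$ subconverge to some $g_\infty$ in the stated sense. It remains to identify $g_\infty$ with the metric $g$ of $X$.

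For fixed $k$, the approximations of $F_i$ in Proposition~\ref{sob} have uniformly bounded gradients and Laplacians. So their gradients subconverge strongly in $L^2_{loc}$ \cite{AH}. The errors in the gradients are at most $C2^{-k/2}$ in $L^2$, uniformly in $i$. Hence $g_i^{ab}\sqrt{\det g_i}$ converges weakly to $g^{ab}\sqrt{\det g}$. Also $\sqrt{\det g_i}$ converges weakly to $\sqrt{\det g}$, by convergence of volumes. Thus $g_\infty=g$.

The last assertion follows from Theorem~\ref{tame} and Lemma~\ref{stab} with $K=X$, since an embedding of $X$ in $M_i$ has open and closed image.
\end{proof}

\begin{remark}[Optimality of the exponent]
Let $X$ be the product of $\R^{N-2}$ and a flat cone of angle less than $2\pi$. It is a limit of manifolds, and $X=X^*$ if the angle is close to $2\pi$. Suppose that $g\in W^{1,2}$ in a biLipschitz chart meeting the axis. Then $s^{2-N}\int_{B(z,s)}|\nabla g|^2\to0$ at $\H^{N-2}$-almost every $z$, hence at some point of the axis. Blow up at this point. The metrics subconverge in $L^2_{loc}$ to a constant one, and the inverse charts subconverge to a biLipschitz homeomorphism $\psi:\R^N\to X$. Away from the axis $X$ is flat, and Reshetnyak's rigidity theorem \cite{Re} shows that $\psi$ is a local isometry there. So $X$ is isometric to $\R^N$, which is false. Theorems~\ref{main} and~\ref{star} therefore fail for $q=2$.
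\end{remark}

\section*{Appendix: The handle lemma}

We prove Lemma~\ref{handle} by following Sullivan \cite{Su} and keeping track of tameness. If $m=0$, extend $h$ by the identity. So let $m\ge1$. We write $o(1)$ for quantities that tend to $0$ with the displacement of $h$, independently of $L$.

\smallskip
\emph{Filling a ball.} Let $k$ be a tame embedding of $\{1<|z|<100\}\subset\R^N$ with displacement $o(1)$. Choose a smooth radial diffeomorphism $\tau$ with $\tau z=z$ for $|z|\le2$ and $\tau z=z/2$ for $|z|\ge16$. Extend $k\tau k^{-1}$ by the identity to $\{|z|\le3/2\}$, and put
$$T(z)=k\tau k^{-1}\big(\tau^{-1}(z/2)\big).$$
Then $T(z)=z/2+o(1)$. Moreover $T(z)=z/2$ for $|z|\le3$, and $T(k(z))=k(z/2)$ for $17\le|z|\le90$. Therefore
$$H(z)=T^j(k(2^jz))\quad\text{for }j\ge0,\ 9<2^j|z|<90,\qquad H(0)=0,$$
is well defined on $B(0,90)$, and equals $k$ for $|z|>9$. It satisfies $H(z/2)=H(z)/2$ for $|z|\le2$. Thus only a bounded number of compositions matter, and $|H(z)-z|\le o(1)|z|$. As $H$ is injective on every annulus of ratio $2$, it is an embedding. It is uniformly tame by Lemma~\ref{calc}(c).

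\smallskip
\emph{Passing to a closed manifold.} There is a closed hyperbolic $m$-manifold $Q$ such that the complement of a point admits a smooth immersion $\iota$ in $\R^m$ \cite{Su}, see also \cite[\S2]{TV}. For $m=1$ we take a circle. Choose a coordinate ball $D\cong B^m(101)$ about the missing point. Take $A>20$ so large that $\iota$ maps the complement of $B^m(1/4)\subset D$ into $B^m(A/2)$.

Pull back $h$ by $\iota\times\id$, and extend it by the identity where $|y|>1/2$. We obtain an embedding, with displacement $o(1)$, of the complement of $\{|x|\le1/2,\ |y|\le1/2\}\subset D\times\R^i$ in $Q\times\R^i$. Fill in the missing part by the construction above. The result is a uniformly tame homeomorphism of $Q\times\R^i$, with displacement $o(1)$, equal to the identity where $|y|\ge10$. Let $\tilde h$ be its lift to $\mathbb H^m\times\R^i$ with displacement $o(1)$.

\smallskip
\emph{Compactifying.} Identify $\mathbb H^m$ with the unit ball by the Poincar\'e model, with the origin above a point outside $\bar D$. Having composed $\iota$ with a diffeomorphism of $\R^m$ at the outset, we may assume that the composition of the covering map and $\iota$ is the identity near $0$. Then $\tilde h=h$ where $|x|$ is small.

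Let $\lambda:B^m(1)\to(0,1]$ be smooth, equal to $1$ near $0$ and to $1-|x|^2$ near the boundary. Put $\beta(x,y)=(x,\lambda(x)y)$. Define
$$g=\beta\circ\tilde h\circ\beta^{-1}\quad\text{on }B^m(1)\times\R^i,\qquad g=\id\quad\text{elsewhere}.$$
On the product of a unit hyperbolic ball about $x$ and $\{|y|\le11\}$, the map $\beta$ is a similarity of ratio $1-|x|$ composed with a diffeomorphism from a $C^2$-bounded family. Also $g=\id$ outside $\{|x|<1,\ |y|\le10\lambda(x)\}$.

Let $S=S^{m-1}\times\{0\}$. It follows that $g$ moves each point $z$ by at most $o(1)\,d(z,S)$, and is uniformly tame at a scale comparable to $d(z,S)$ near each $z\notin S$. So $g$ is a uniformly biLipschitz homeomorphism with displacement $o(1)$. The sphere $S$ has codimension $i+1\ge2$, so $d(\cdot,S)^{-p}$ is locally integrable. By Lemma~\ref{calc}(c), $g$ is uniformly tame. Finally, $g=h$ on $B^m(a)\times B^i(A)$ for a small fixed $a$. \qed

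\begin{thebibliography}{99}

\bibitem{Al} M.~Alattar. Deformations of Lipschitz homeomorphisms. arXiv:2409.06170.

\bibitem{ABS} L.~Ambrosio and J.~Bertrand. On the regularity of Alexandrov surfaces with curvature bounded below. \emph{Anal. Geom. Metr. Spaces}, 4:282--287, 2016.

\bibitem{AB} L.~Ambrosio and J.~Bertrand. DC calculus. \emph{Math. Z.}, 288:1037--1080, 2018.

\bibitem{AH} L.~Ambrosio and S.~Honda. New stability results for sequences of metric measure spaces with uniform Ricci bounds from below. In \emph{Measure theory in non-smooth spaces}, 1--51. De Gruyter, 2017.

\bibitem{AC} M.~Anderson and J.~Cheeger. $C^\alpha$-compactness for manifolds with Ricci curvature and injectivity radius bounded below. \emph{J. Differential Geom.}, 35:265--281, 1992.

\bibitem{BL} M.~Bonk and U.~Lang. Bi-Lipschitz parameterization of surfaces. \emph{Math. Ann.}, 327:135--169, 2003.

\bibitem{BNS} E.~Bru\`e, A.~Naber, and D.~Semola. Boundary regularity and stability for spaces with Ricci bounded below. \emph{Invent. Math.}, 228:777--891, 2022.

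\bibitem{BGP} Yu.~Burago, M.~Gromov, and G.~Perelman. A.~D.~Alexandrov spaces with curvature bounded below. \emph{Russian Math. Surveys}, 47(2):1--58, 1992.

\bibitem{CJN} J.~Cheeger, W.~Jiang, and A.~Naber. Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below. \emph{Ann. of Math.}, 193:407--538, 2021.

\bibitem{EK} R.~Edwards and R.~Kirby. Deformations of spaces of imbeddings. \emph{Ann. of Math.}, 93:63--88, 1971.

\bibitem{GV} D.~Gauld and J.~V\"ais\"al\"a. Lipschitz and quasiconformal flattening of spheres and cells. \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.}, 4:371--382, 1979.

\bibitem{Gi} N.~Gigli. Nonsmooth differential geometry. \emph{Mem. Amer. Math. Soc.}, 251, 2018.

\bibitem{GT} N.~Gigli and L.~Tamanini. Second order differentiation formula on $RCD^*(K,N)$ spaces. \emph{J. Eur. Math. Soc.}, 23:1727--1795, 2021.

\bibitem{GW} R.~Greene and H.~Wu. On the subharmonicity and plurisubharmonicity of geodesically convex functions. \emph{Indiana Univ. Math. J.}, 22:641--653, 1973.

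\bibitem{HZ} S.~Honda and R.~Zhang. Regularity and structure of spaces with synthetic Ricci bounds and positive injectivity radius. arXiv:2608.16021.

\bibitem{JLZ} R.~Jiang, H.~Li, and H.~Zhang. Heat kernel bounds on metric measure spaces and some applications. \emph{Potential Anal.}, 44:601--627, 2016.

\bibitem{Kreg} V.~Kapovitch. Regularity of limits of noncollapsing sequences of manifolds. \emph{Geom. Funct. Anal.}, 12:121--137, 2002.

\bibitem{Kstab} V.~Kapovitch. Perelman's stability theorem. In \emph{Surveys in differential geometry XI}, 103--136. International Press, 2007.

\bibitem{LN} N.~Li and A.~Naber. Quantitative estimates on the singular sets of Alexandrov spaces. \emph{Peking Math. J.}, 3:203--234, 2020.

\bibitem{MN} A.~Mondino and A.~Naber. Structure theory of metric measure spaces with lower Ricci curvature bounds. \emph{J. Eur. Math. Soc.}, 21:1809--1854, 2019.

\bibitem{OA} OpenAI. Bi-Lipschitz coordinates at regular points of noncollapsed RCD spaces. Preprint, github.com/openai/math, 2026.

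\bibitem{OS} Y.~Otsu and T.~Shioya. The Riemannian structure of Alexandrov spaces. \emph{J. Differential Geom.}, 39:629--658, 1994.

\bibitem{Morse} G.~Perelman. Elements of Morse theory on Aleksandrov spaces. \emph{St. Petersburg Math. J.}, 5:205--213, 1994.

\bibitem{DC} G.~Perelman. DC structure on Alexandrov space. Preprint, 1994.

\bibitem{Pe1} A.~Petrunin. Applications of quasigeodesics and gradient curves. In \emph{Comparison geometry}, 203--219. Cambridge Univ. Press, 1997.

\bibitem{Pe2} A.~Petrunin. Alexandrov meets Lott--Villani--Sturm. \emph{M\"unster J. Math.}, 4:53--64, 2011.

\bibitem{Ra} T.~Rajala. Interpolated measures with bounded density in metric spaces satisfying the curvature-dimension conditions of Sturm. \emph{J. Funct. Anal.}, 263:896--924, 2012.

\bibitem{Re} Yu.~Reshetnyak. Liouville's theorem on conformal mappings for minimal regularity assumptions. \emph{Siberian Math. J.}, 8:631--634, 1967.

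\bibitem{SS} L.~Siebenmann and D.~Sullivan. On complexes that are Lipschitz manifolds. In \emph{Geometric topology}, 503--525. Academic Press, 1979.

\bibitem{Su} D.~Sullivan. Hyperbolic geometry and homeomorphisms. In \emph{Geometric topology}, 543--555. Academic Press, 1979.

\bibitem{TV} P.~Tukia and J.~V\"ais\"al\"a. Lipschitz approximation and quasiconformal extension. \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.}, 6:303--342, 1981.

\bibitem{ZZ} H.-C.~Zhang and X.-P.~Zhu. Ricci curvature on Alexandrov spaces and rigidity theorems. \emph{Comm. Anal. Geom.}, 18:503--553, 2010.

\end{thebibliography}

\end{document}
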